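\documentclass[11pt]{article}
\usepackage{enumerate,amsmath,amsthm,amssymb,fullpage,hyperref}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Grid}{\mathrm{Grid}}
\newcommand{\Geom}{\mathrm{Geom}}
\newcommand{\rk}{\mathrm{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On rationality and first-order limit laws for permutation classes of growth rate less than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finitely based permutation class of growth rate less than $4$ has a rational generating function and satisfies a first-order limit law in the Theory of Two Orders (TOTO). Both statements were previously known for growth rates less than $\kappa\approx 2.206$. For rationality the constant $4$ is best possible, and in neither statement can the finite basis be dispensed with.

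The main step is a structure theorem for arbitrary permutation classes: a class has bounded pathwidth if and only if it contains neither a symmetry of $\Av(231)$ nor monotone grid classes of arbitrarily long paths. We also obtain a first-order limit law for every class with finitely many simple permutations.
\end{abstract}

\section{Introduction}

How quickly can a permutation class grow before it stops behaving like a regular language? The \emph{small} classes, those of growth rate less than $\kappa\approx2.206$, behave like regular languages in a strong sense. They have rational generating functions, they are logically isomorphic to regular languages, and the probability of each first-order property converges. The classes $\Av(231)$ and $\Av(321)$ have growth rate $4$ and are counted by the Catalan numbers, so no regular language can encode them. The theory of small classes rests on an explicit classification which stops at $\kappa$.

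In this paper we close the gap between $\kappa$ and $4$ for all classes defined by finitely many forbidden patterns. In place of a classification we determine what prevents a class from having a linear decomposition of bounded width. There are two obstructions, one exemplified by each of the Catalan classes, and each forces growth rate at least $4$. We review earlier work below and state our results in Section~\ref{sub:results}.

\subsection{Background and motivation}

\subsubsection{Permutation classes}

The \emph{lower} and \emph{upper growth rates} of a class $\cP$ are the limit inferior and limit superior of $|\cP_n|^{1/n}$. They are finite for every proper class, by the theorem of Marcus and Tardos~\cite{MT}. Kaiser and Klazar~\cite{KK} showed that below the golden ratio growth is polynomial. Vatter~\cite{V} described the structure of small classes, and Albert, Ru\v{s}kuc and Vatter~\cite{ARV} deduced that they have rational generating functions. Their results also show that small classes are finitely based. At growth rate $\kappa$ there are uncountably many generating functions~\cite{V}, so a rationality theorem beyond $\kappa$ needs a further hypothesis.

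Such theorems are known inside particular classes. A subclass of the separable permutations is rational if it contains no symmetry of $\Av(231)$~\cite{AAV}, and a proper subclass of $\Av(321)$ is rational if it is finitely based~\cite{ABRV}. These results point to $4$ as the threshold for finitely based classes, and we claim no credit for that question.

Width parameters of permutations were introduced by Ahal and Rabinovich~\cite{AR} in the study of pattern matching. Jel\'inek, Opler and Pek\'arek~\cite{JOP} showed that grid classes of long paths force unbounded treewidth. Brignall, Korpelainen and Vatter~\cite{BKV} showed that among cographs the only obstructions to bounded linear clique-width are the quasi-threshold graphs and their complements. These are the inversion graphs of the symmetries of $\Av(231)$.

\subsubsection{Logical limit laws}

Let $\boldsymbol\sigma_n$ be uniformly distributed on $\cP_n$. The class $\cP$ satisfies a \emph{first-order limit law} if $\mathbb P(\boldsymbol\sigma_n\models\Psi)$ converges for every first-order TOTO sentence $\Psi$. Braunfeld and Kukla~\cite{BK} proved such a law for layered permutations and conjectured it for all proper classes. It was established for $\Av(231)$ by Albert, Bouvel, F\'eray and Noy~\cite{ABFN}, and for $\Av(321)$ by \"Ozdemir~\cite{O}.

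The work closest to ours concerns small classes. Markstr\"om and R\"aty~\cite{MR} encoded each of them by a regular language, compatibly with monadic second-order logic, and derived the limit law. Falgas-Ravry, Markstr\"om, R\"aty and Skerman~\cite{FMRS} then showed that the set of limiting probabilities is finite in the case of polynomial growth and dense in $[0,1]$ otherwise.

\subsection{Contributions of this paper}\label{sub:results}

\begin{theorem}\label{thm:main}
Let $\cP$ be an infinite, finitely based permutation class with lower growth rate less than $4$.
\begin{enumerate}[(i)]
\item There is a length-preserving bijection from $\cP$ to a regular language, under which the subsets of $\cP$ definable in monadic second-order logic correspond exactly to the regular sublanguages. In particular, $\cP$ and all these subsets have rational generating functions.
\item We have $|\cP_n|=(\alpha+o(1))\,n^c\beta^n$ for some $\alpha>0$, $\beta\geq1$ and integer $c\geq0$.
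\item For every first-order sentence $\Psi$, the probability $\mathbb P(\boldsymbol\sigma_n\models\Psi)$ converges, with error $O(n^{-1})$, to an element of $\mathbb Q(\beta)$.
\end{enumerate}
\end{theorem}

The Catalan classes show that the constant $4$ is optimal in (i) and (ii). We do not claim that it is optimal in (iii).

Theorem~\ref{thm:main} rests on the following structural result, which does not assume a finite basis. Its terms are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:width}
A permutation class has bounded pathwidth if and only if it contains no symmetry of $\Av(231)$ and does not have the long path property. In particular, every class with lower growth rate less than $4$ has bounded pathwidth.
\end{theorem}

We shall in fact prove the conclusions of Theorem~\ref{thm:main} for all infinite, finitely based classes of bounded pathwidth, whatever their growth rate. The passage from generating functions to limit laws works for algebraic functions too. This gives the following extension of~\cite{ABFN}, which covers every infinite class of separable permutations.

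\begin{theorem}\label{thm:simples}
Every infinite permutation class with finitely many simple permutations satisfies a first-order limit law.
\end{theorem}

Finally, the finite basis is needed for the limit law in Theorem~\ref{thm:main}, just as it is for rationality.

\begin{proposition}\label{prop:example}
There is a permutation class of growth rate less than $3$ which does not satisfy a first-order limit law.
\end{proposition}

\section{Preliminaries}\label{sec:prelim}

\subsection{Permutations and TOTO}

We regard a permutation as a finite set of points with two linear orders, $\leq_1$ by position and $\leq_2$ by value. TOTO formulae are built from these two relations. Monadic second-order (MSO) formulae may also quantify over sets of points. A \emph{permutation class} is a set of permutations closed under taking patterns. It is \emph{proper} if it omits some permutation, and \emph{finitely based} if it consists of the permutations avoiding a finite list of patterns. A finitely based class is therefore defined by a first-order sentence. We write $\cP^\Psi$ for the set of members of $\cP$ satisfying $\Psi$.

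We use $\oplus$ and $\ominus$ for direct and skew sums. The \emph{symmetries of $\Av(231)$} are $\Av(132)$, $\Av(213)$, $\Av(231)$ and $\Av(312)$. A \emph{box} is a product $I\times J$ of an interval of positions and an interval of values. Two boxes are \emph{independent} if their projections to each axis are disjoint.

\subsection{Grid classes}

Let $M$ be a matrix with entries in $\{-1,0,1\}$. The class $\Grid(M)$ consists of the permutations which can be divided by horizontal and vertical lines into cells that are decreasing, empty or increasing according to the entries of $M$. Its subclass $\Geom(M)$ consists of those which can be drawn on the corresponding diagonals of a grid of unit squares. The \emph{row-column graph} of $M$ is the bipartite graph on its columns and rows with an edge for each non-zero entry.

\begin{proposition}[\cite{AABRV}, Bevan~\cite{B}]\label{prop:grid}
If the row-column graph of $M$ is a forest, then $\Grid(M)=\Geom(M)$. For every $M$, the growth rate of $\Grid(M)$ exists and is the square of the spectral radius of the row-column graph.
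\end{proposition}

Adapting the terminology of~\cite{JOP}, we say that $\cP$ has the \emph{long path property} if for every $k\geq2$ it contains a class $\Grid(M)$ whose row-column graph is a path on $k$ vertices. This path has spectral radius $2\cos(\pi/(k+1))$. Hence a class with the long path property has lower growth rate at least $4$.

We also need a piercing theorem. Its case $d=2$ is the rectangle lemma used in~\cite{V}. Given $d$ disjoint finite linear orders, a \emph{$d$-interval} is a union of $d$ intervals, one from each order.

\begin{proposition}[Gy\'arf\'as and Lehel~\cite{GL}]\label{prop:GL}
For all $d$ and $m$ there is a number $g(d,m)$ with the following property. If a family of $d$-intervals has no $m$ pairwise disjoint members, then some set of at most $g(d,m)$ elements meets every member.
\end{proposition}

\subsection{Width and rank}

The \emph{adjacency graph} $G(\sigma)$ has the points of $\sigma$ as its vertices, two being joined if they are consecutive in $\leq_1$ or in $\leq_2$. For a set $A$ of points, let $\partial A$ be the number of edges with exactly one end in $A$. The \emph{width} of $\sigma$ is the least $k$ for which the points can be linearly ordered so that $\partial A\leq k$ for all initial segments $A$. This is the cutwidth of $G(\sigma)$. Since all degrees are at most $4$, it is bounded on a class precisely when the pathwidth of $G(\sigma)$ is, and we then say that the class has \emph{bounded pathwidth}.

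To count permutations we shall need orderings which are also definable. Fix an enumeration $\varphi_1(x,y),\varphi_2(x,y),\dots$ of the first-order formulae in $\leq_1$, $\leq_2$ and countably many unary predicates.

\begin{definition}
A set $A$ of points of $\sigma$ is \emph{$k$-tame} if the following holds for some $i\leq k$ and some interpretation of the unary predicates as subsets of $A$. The formula $\varphi_i$, evaluated in the subpermutation $A$, defines a linear order on $A$, and every initial segment $A'$ of this order (including $A$) satisfies $\partial A'\leq k$ in $G(\sigma)$.
\end{definition}

Every finite set is $k$-tame for some $k$, as one sees from the order $\leq_1$.

\begin{lemma}\label{lem:union}
A union of two $k$-tame sets is $k'$-tame, where $k'$ depends only on $k$.
\end{lemma}
\begin{proof}
Order $A\cup B$ by listing $A$ in its given order, and then $B\setminus A$ in the order of $B$. Each initial segment is a union of initial segments of $A$ and $B$, so it has boundary at most $2k$. The order is defined by adding predicates for $A$ and $B$ and relativising the two formulae to them.
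\end{proof}

\begin{definition}
Every permutation, including the empty one, has \emph{rank} at least $0$. A permutation has rank at least $r+1$ if it contains one of
\begin{equation}\label{eq:ops}
1\ominus(\theta\oplus\theta'),\qquad(\theta\oplus\theta')\ominus1,\qquad1\oplus(\theta\ominus\theta'),\qquad(\theta\ominus\theta')\oplus1,
\end{equation}
where $\theta$ and $\theta'$ have rank at least $r$. The rank $\rk(I\times J)$ of a box is the rank of the pattern formed by the points in it.
\end{definition}

Thus a box has rank $0$ exactly when it is empty. Rank is monotone under containment, and is unchanged by reversing or exchanging the axes.

\begin{lemma}\label{lem:rank}
If $\cP$ contains no symmetry of $\Av(231)$, then its members have bounded rank.
\end{lemma}
\begin{proof}
For each of the four operations $\omega(\theta,\theta')$ in~\eqref{eq:ops}, let $T_0^\omega$ be empty and let $T^\omega_{i+1}=\omega(T^\omega_i,T^\omega_i)$. Let $h_\omega(\sigma)$ be the largest $i$ such that $\sigma$ contains $T^\omega_i$, and let $h(\sigma)$ be the vector of these four numbers. Suppose $\sigma$ contains $\omega(\theta,\theta')$. Then $h(\sigma)$ dominates both $h(\theta)$ and $h(\theta')$. It cannot equal both, because $h_\omega(\sigma)>\min(h_\omega(\theta),h_\omega(\theta'))$. By induction, the sum of the entries of $h(\sigma)$ is at least the rank of $\sigma$.

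A class of unbounded rank therefore contains all the $T_i^\omega$ for one operation $\omega$. By symmetry we may take this to be the first. Every non-empty member of $\Av(231)$ has the form $\theta\oplus(1\ominus\theta')$ with $\theta,\theta'\in\Av(231)$, and this is contained in $T^\omega_{i+2}$ if $\theta$ and $\theta'$ are contained in $T^\omega_i$. So the class contains $\Av(231)$.
\end{proof}

\section{The structure theorem}\label{sec:structure}

Our goal in this section is the following strengthening of the harder implication in Theorem~\ref{thm:width}.

\begin{theorem}\label{thm:tame}
Suppose $\cP$ contains no symmetry of $\Av(231)$ and does not have the long path property. Then there is a $k$ such that, for every $\sigma\in\cP$, the set of all points of $\sigma$ is $k$-tame.
\end{theorem}

\subsection{Strategy}

We pass from a sequence of counterexamples to one infinite permutation and compactify its two axes. We join a location on one axis to a location on the other if points of the permutation accumulate at that pair. The components of the resulting graph are called orbits. Excluding long paths bounds the size of an orbit, and excluding the symmetries of $\Av(231)$ bounds the ranks with which we label its edges. So there are finitely many kinds of orbit.

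By compactness it is enough to find a tame neighbourhood of every orbit. We consider a minimal orbit for which this fails, and pack a neighbourhood with as many disjoint copies of it as possible. The ranks force these copies to run in parallel, dividing the neighbourhood into slices which interact only with nearby slices. Minimality lets us treat each slice, and we then concatenate the results.

The slices play a role similar to that of the panels in~\cite{ABRV}, and our comparison of orbits is in the spirit of Stallings' folding of graphs. The argument gives no explicit value of $k$.

\subsection{Setting up}

Let $\cP$ be as in Theorem~\ref{thm:tame}. By Lemma~\ref{lem:rank}, its members have rank at most some $R$. There is also an integer $s\geq2$ such that
\begin{equation}\label{eq:s}
\text{$\cP$ contains no $\Grid(M)$ whose row-column graph is a tree on $s+1$ vertices.}
\end{equation}
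Indeed, a large tree contains a long path or a vertex of large degree $d$. In the second case $\Grid(M)$ contains every permutation of length $d$, which is impossible for large $d$.

Suppose that the theorem fails, and for each $k$ choose $\sigma_k\in\cP$ whose point set is not $k$-tame. Let $\sigma$ be the ultraproduct of the $\sigma_k$ over a non-principal ultrafilter. Write $X$ and $Y$ for its axes of positions and values, taken to be disjoint. As usual, an object is \emph{internal} if it is represented by a sequence of objects in the $\sigma_k$, and \emph{finite} always means finite in the ordinary sense. By \L o\'s's theorem, statements true in all the $\sigma_k$ transfer to internal objects. In particular:
\begin{itemize}
\item every finite pattern of $\sigma$ lies in $\cP$, and every box has rank at most $R$;
\item Proposition~\ref{prop:GL} holds for internal families;
\item an internal integer-valued function on $\{1,\dots,N\}$ attains its maximum, even when $N$ is infinite.
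\end{itemize}
An internal set of points is \emph{tame} if it is $k$-tame for some finite $k$. Finite unions of tame sets are tame by Lemma~\ref{lem:union}, and the set of all points of $\sigma$ is not tame.

An \emph{interval} of $X$ or $Y$ is a non-empty set $[a,b]$ with endpoints in that axis. A \emph{region} is a finite union of intervals. For a region $U$, let $P_1(U)$ be the set of points with at least one coordinate in $U$, and $P_2(U)$ the set of points with both coordinates in $U$.

The regions form a Boolean algebra of subsets of $X\cup Y$. We call its ultrafilters \emph{sites}, and write $u\in U$ if the region $U$ belongs to the ultrafilter $u$. The sites form a compact Hausdorff space, in which the intervals are a base of clopen sets. The principal ultrafilters are the elements of $X\cup Y$, and the other sites are called \emph{gaps}. Every gap lies in an interval avoiding any prescribed finite set of elements.

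\begin{definition}
For sites $u\in X$ and $v\in Y$, let $\rho(uv)$ be the least rank of a box $I\times J$ with $u\in I$ and $v\in J$. Join $u$ and $v$ by an edge, labelled $\rho(uv)$, if $\rho(uv)>0$. The connected components of this graph are the \emph{orbits}.
\end{definition}

The two coordinates of a point of $\sigma$ form an orbit, which we call \emph{trivial}. All other orbits consist of gaps. When $uv$ is an edge, we list the site in $X$ first in writing a box such as $I_u\times I_v$.

\subsection{Properties of orbits}

\begin{lemma}\label{lem:copies}
Let $F$ be a finite set of gaps, and let $I_u\ni u$, for $u\in F$, be pairwise disjoint intervals. For every finite $m$ there are pairwise disjoint intervals $I_u^j\subseteq I_u$, for $u\in F$ and $j\in[m]$, such that $\rk(I^j_u\times I^j_v)\geq\rho(uv)$ for every $j$ and every edge $uv$ within $F$.
\end{lemma}
\begin{proof}
Consider all tuples of intervals $(J_u)_{u\in F}$ with $J_u\subseteq I_u$ and $\rk(J_u\times J_v)\geq\rho(uv)$ for every edge $uv$ within $F$. They form an internal family of $|F|$-intervals. It includes every tuple with $u\in J_u\subseteq I_u$ for all $u$, so no finite set of elements meets all its members. Now apply Proposition~\ref{prop:GL}.
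\end{proof}

\begin{lemma}\label{lem:small}
Every orbit has at most $s$ sites.
\end{lemma}
\begin{proof}
Otherwise some orbit contains a tree $T$ on $s+1$ gaps. Choose disjoint intervals $I_u$ around them and apply Lemma~\ref{lem:copies}. By repeated use of the Erd\H os--Szekeres theorem and the pigeonhole principle, there are signs $\epsilon_u\in\{-1,1\}$ with the following property. For arbitrarily large $m$ we can arrange that $I_u^1,\dots,I_u^m$ is increasing whenever $\epsilon_u=1$ and decreasing whenever $\epsilon_u=-1$.

Let $M$ have as its columns and rows the vertices of $T$ in $X$ and in $Y$, in the order of the intervals $I_u$. Put $M_{uv}=\epsilon_u\epsilon_v$ on the edges of $T$, and $M_{uv}=0$ elsewhere. Draw a member of $\Geom(M)$ on the diagonals, and orient each column and row $u$ according to $\epsilon_u$. Each point is then at the same distance from the start of its column as from the start of its row. After a small perturbation these distances are distinct.

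If the point with the $j$-th smallest distance lies in the cell $uv$, replace it by a point of $\sigma$ in the non-empty box $I_u^j\times I_v^j$. This preserves both orders. Hence $\cP\supseteq\Geom(M)=\Grid(M)$, contrary to~\eqref{eq:s}.
\end{proof}

\begin{definition}
A \emph{frame} for an orbit $\Gamma$ is a tuple of pairwise disjoint intervals $I_u\ni u$, for $u\in\Gamma$, such that $\rk(I_u\times I_v)=\rho(uv)$ for all $u,v\in\Gamma$ with $u\in X$ and $v\in Y$.
\end{definition}

In a frame, the box $I_u\times I_v$ is empty unless $uv$ is an edge.

\begin{lemma}\label{lem:frames}
Let $U$ be a region containing an orbit $\Gamma$. Then $U$ contains a frame for $\Gamma$. Moreover, there are intervals $I'_u\ni u$, for $u\in\Gamma$, with $P_1(I'_u)\subseteq P_2(U)$.
\end{lemma}
\begin{proof}
For the first assertion, choose a box attaining each of the finitely many minima $\rho(uv)$. Then take disjoint intervals $I_u\ni u$ inside $U$ and inside the sides of all the relevant boxes.

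For the second, fix $u\in\Gamma$, say with $u\in X$. No site $v\in Y\setminus U$ is adjacent to $u$, so each such pair $(u,v)$ lies in an empty box. By compactness, the $Y$-sides of finitely many of these boxes cover $Y\setminus U$. Take $I'_u\ni u$ inside $U$ and inside all their $X$-sides.
\end{proof}

We next compare an orbit with the orbits near it.

\begin{definition}
A \emph{morphism} between orbits is a graph homomorphism $\pi:\Delta\to\Gamma$ such that $\rho(e)\leq\rho(\pi e)$ for every edge $e$, with strict inequality whenever some other edge $e'$ shares a vertex with $e$ and has $\pi e'=\pi e$.
\end{definition}

A composition of morphisms is a morphism: if it identifies two edges with a common vertex, then a strict inequality occurs at the step where they are first identified.

\begin{lemma}\label{lem:morphism}
Let $(I_u)$ be a frame for $\Gamma$, and let $\Delta$ be an orbit contained in $\bigcup_uI_u$. The map $\pi:\Delta\to\Gamma$ which sends the sites in $I_u$ to $u$ is a morphism.
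\end{lemma}
\begin{proof}
If an edge $e$ of $\Delta$ has its ends in $I_u$ and $I_v$, then $0<\rho(e)\leq\rk(I_u\times I_v)=\rho(uv)$. It remains to check strictness. By symmetry, let $e=xy$ and $e'=xy'$, where $x\in I_u\subseteq X$ and $y,y'\in I_v$ are distinct. Then $\Delta$ is not trivial. Choose disjoint intervals around $y$ and $y'$ inside $I_v$, and apply Lemma~\ref{lem:copies} to $\{x,y,y'\}$ with $m=4$. Number the four tuples from left to right in $I_u$.

The second and third tuples give two independent boxes for $e$, each of rank at least $\rho(e)$. Take a point from the box for $e'$ in each of the first and fourth tuples. One of these points is to the left of both boxes and the other is to the right of both. Either both points are above both boxes, or both are below. Whether the two boxes form a direct or a skew sum, one of the points completes a pattern in~\eqref{eq:ops}. Thus $\rho(uv)=\rk(I_u\times I_v)>\rho(e)$.
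\end{proof}

\begin{lemma}\label{lem:iso}
If there are morphisms $\pi:\Delta\to\Gamma$ and $\pi':\Gamma\to\Delta$, then $\pi$ is a label-preserving isomorphism.
\end{lemma}
\begin{proof}
It suffices to show that a morphism from an orbit to itself is a label-preserving automorphism, and to apply this to both compositions. Orbits are finite, so some power $\iota$ of such a morphism is idempotent and has a fixed vertex.

Suppose $\iota$ is not the identity. By connectivity there is an edge joining a fixed vertex $u$ to a vertex $v$ which is not fixed. The edge $e$ joining $u$ to $\iota(v)$ is a different edge at $u$ with the same image. Hence $\rho(e)<\rho(\iota e)=\rho(e)$, which is absurd. So the morphism has finite order. It never decreases labels, and therefore preserves them.
\end{proof}

\subsection{Constructing tame neighbourhoods}

\begin{definition}
An orbit $\Gamma$ is \emph{good} if for every region $U\supseteq\Gamma$ there are a region $U'\supseteq\Gamma$ and a tame set $A$ with $P_1(U')\subseteq A\subseteq P_2(U)$. Otherwise it is \emph{bad}.
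\end{definition}

Trivial orbits are good, since a single point is tame.

\begin{proposition}\label{prop:good}
Every orbit is good.
\end{proposition}
\begin{proof}
Suppose that there are bad orbits. Up to isomorphism there are finitely many graphs with at most $s$ vertices and labels in $[R]$. We may therefore choose a bad orbit $\Gamma$ which is minimal among bad orbits in the preorder given by the existence of morphisms. By Lemma~\ref{lem:iso},
\begin{equation}\label{eq:minimal}
\text{every morphism from a bad orbit to $\Gamma$ is a label-preserving isomorphism.}
\end{equation}

Let $U\supseteq\Gamma$ be a region witnessing that $\Gamma$ is bad. Take a frame $(I_u)$ inside $U$ and put $I=\bigcup_uI_u$. A \emph{copy} is a tuple of intervals $J_u\subseteq I_u$, for $u\in\Gamma$, such that $\rk(J_u\times J_v)=\rho(uv)$ for every edge $uv$ of $\Gamma$. The frame itself is a copy. Choose an internal family of pairwise disjoint copies whose size $N$ is as large as possible.

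\begin{claim}\label{claim:parallel}
The copies can be numbered $1,\dots,N$, and each $I_u$ can be oriented, so that the copies occur in this order along every $I_u$.
\end{claim}
\begin{proof}
For an edge $uv$, the copies give $N$ independent boxes of rank $\rho(uv)\geq1$ inside $I_u\times I_v$. If three of them were arranged in a non-monotone pattern, then two of them and a point of the third would give a pattern in~\eqref{eq:ops}. This would force $\rk(I_u\times I_v)>\rho(uv)$. So the boxes form a monotone sequence, and the orders of the copies along $I_u$ and $I_v$ are equal or opposite. The claim follows since $\Gamma$ is connected.
\end{proof}

Cut each $I_u$ immediately before each of the copies $2,\dots,N$. This divides it into $N$ intervals. Let the \emph{slice} $S_j$ be the union over $u$ of the $j$-th intervals, and let $S[i,j]$ be the union of the slices with indices from $i$ to $j$. These sets are regions.

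\begin{claim}\label{claim:band}
If a point has its coordinates in $S_i$ and $S_j$, then $|i-j|\leq2$. Consequently, if a site in $S[i,j]$ has a neighbour in $I$, that neighbour lies in $S[i-2,j+2]$.
\end{claim}
\begin{proof}
The point lies in $I_u\times I_v$ for some edge $uv$. If $|i-j|\geq3$, take two copies with indices strictly between $i$ and $j$. In the orientations of Claim~\ref{claim:parallel}, their boxes for $uv$ form a direct sum, and the point is to the upper left of both or to the lower right of both. Again this forces $\rk(I_u\times I_v)>\rho(uv)$. The second assertion follows from the first and the definition of adjacency.
\end{proof}

\begin{claim}\label{claim:slice}
If $\Delta$ is a bad orbit contained in $I$, then no site of $\Delta$ lies in a single slice $S_j$.
\end{claim}
\begin{proof}
Otherwise $\Delta\subseteq S[j-2s,j+2s]$, by Lemma~\ref{lem:small} and Claim~\ref{claim:band}. By Lemma~\ref{lem:morphism} and~\eqref{eq:minimal}, the orbit $\Delta$ has exactly one site in each $I_u$, and has the same edges and labels as $\Gamma$. Its sites are gaps because it is bad. Lemma~\ref{lem:copies} now gives $4s+2$ disjoint copies inside $S[j-2s,j+2s]$. This region meets at most $4s+1$ of our chosen copies. Replacing them by the new ones contradicts the maximality of $N$.
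\end{proof}

We next choose a range of slices which contains $\Gamma$ and is far from the ends of the frame.

\begin{claim}\label{claim:range}
There are indices $a<b$, with $a-2s-1\geq1$ and $b+2s+1\leq N$, such that $\Gamma\subseteq S[a,b]$ and $P_1(S[a-2s,b+2s])\subseteq P_2(I)$.
\end{claim}
\begin{proof}
For $u\in\Gamma$, let $K_u$ be the set of $j\in\{0,\dots,N\}$ with $u\notin S[1,j]$. This is an initial segment containing $0$ but not $N$. By Claim~\ref{claim:slice} applied to $\Gamma$, it is closed under adding $1$. (It is not internal.) If $v$ is adjacent to $u$ and $j\in K_u$, then $u\in S[j+3,N]$, so $v\in S[j+1,N]$ and $j\in K_v$. Hence all the $K_u$ equal one set $K$.

By Lemma~\ref{lem:frames}, choose intervals with $u\in I'_u\subseteq I_u$ and $P_1(I'_u)\subseteq P_2(I)$. Let the endpoints of $I'_u$ lie in the slices with indices $a_u\leq b_u$. Then $a_u-1\in K$ and $b_u\notin K$. Put
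\[a=\max_ua_u+2s+2,\qquad b=\min_ub_u-2s-2.\]
We have $a\in K$ and $b\notin K$, so $a<b$ and $\Gamma\subseteq S[a,b]$. Also $S[a-2s,b+2s]\subseteq\bigcup_uI'_u$, as required.
\end{proof}

Let $a\leq j\leq b$. By Claim~\ref{claim:range}, every neighbour of a site in $S[j-2s,j+2s]$ lies in $I$. Lemma~\ref{lem:small} and Claim~\ref{claim:band} then show that the orbit of every site in $S_j$ is contained in $S[j-2s,j+2s]$. All these orbits are good, by Claim~\ref{claim:slice}. Apply the definition of goodness to each of them with the region $S[j-2s,j+2s]$. Finitely many of the resulting regions cover $S_j$, and the union of the corresponding tame sets is a tame set $A_j$ with
\begin{equation}\label{eq:Aj}
P_1(S_j)\subseteq A_j\subseteq P_2(S[j-2s,j+2s]).
\end{equation}
Let $k_j$ be the least $k$ for which some $k$-tame set satisfies~\eqref{eq:Aj}. The function $j\mapsto k_j$ is internal and all its values are finite, so its maximum $k$ is finite. We may thus choose the $A_j$ to form an internal family of $k$-tame sets, together with witnesses for their tameness.

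Let $A=A_a\cup\dots\cup A_b$. Order its points first by the least $j$ for which they belong to $A_j$, and then by the given order on that $A_j$. Each initial segment is the union of an initial segment of some $A_{j+1}$ and a possibly empty set $B=A_a\cup\dots\cup A_j$.

To bound $\partial B$, let $pq$ be an edge of $G(\sigma)$ with $p\in A_i$, $a\leq i\leq j$, and $q\notin B$. By~\eqref{eq:Aj}, the point $q$ has a coordinate in $S[i-2s-1,i+2s+1]$. On the other hand $B\supseteq P_1(S[a,j])$. So $i\leq a+2s$ or $i\geq j-2s$. The edge $pq$ leaves $A_i$, and therefore $\partial B\leq(4s+2)k$. Every initial segment of $A$ thus has boundary at most $(4s+3)k$.

\begin{claim}\label{claim:formula}
This order is defined in the subpermutation $A$ by a first-order formula with finitely many internal unary predicates.
\end{claim}

We construct the formula in the Appendix. It follows that $A$ is tame. Since $\Gamma\subseteq S[a,b]$ and $P_1(S[a,b])\subseteq A\subseteq P_2(U)$, this contradicts the choice of $U$.
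\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
By Proposition~\ref{prop:good}, every site lies in a region $U'$ such that $P_1(U')$ is contained in a tame set. Finitely many of these regions cover $X\cup Y$. So the set of all points of $\sigma$ is a finite union of tame sets and is tame, a contradiction.
\end{proof}

From now on all permutations are finite again.

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Theorem~\ref{thm:tame} gives one implication. The statement about growth rates follows from it, since both obstructions force lower growth rate at least $4$. It remains to show that they force unbounded width.

Let $\theta\in\Av(231)$ have width $w\geq1$, and consider any ordering of the points of $1\ominus(\theta\oplus\theta\oplus\theta)\in\Av(231)$. For each of the three blocks $\theta$, choose an initial segment which cuts at least $w$ edges inside that block. Take the segment of middle length. The other two blocks, together with the leftmost point, form a connected set which meets both this segment and its complement. So the segment has boundary at least $w+1$. Hence $\Av(231)$ and its symmetries have unbounded width.

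Now let the row-column graph of $M$ be a path with $m$ columns. Drawing points on the diagonals as in Lemma~\ref{lem:small}, we obtain a member of $\Grid(M)$ consisting of $m$ disjoint \emph{wires}. Each wire has one point in every non-zero cell, and its points are consecutive within each row and column. The wires and the columns are connected sets in the adjacency graph, and every wire meets every column. In any ordering, take the shortest initial segment containing a whole wire or a whole column. If it contains a wire, then it meets all $m$ columns and contains at most one of them, so its boundary is at least $m-1$. The other case is symmetric.
\end{proof}

\section{Regular languages and limit laws}

\subsection{A canonical encoding}

We use a two-dimensional version of the insertion encoding of Albert, Linton and Ru\v{s}kuc~\cite{ALR}. Tameness allows us to select exactly one word for each permutation.

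\begin{proposition}\label{prop:regular}
Every finitely based class $\cP$ of bounded pathwidth satisfies conclusion (i) of Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
By Theorems~\ref{thm:width} and~\ref{thm:tame}, there is a $k$ such that all members of $\cP$ are $k$-tame. Given an ordering $p_1,\dots,p_n$ of the points of a permutation, the \emph{slots} at time $i$ are the maximal intervals formed by $\{p_i,\dots,p_n\}$ in $\leq_1$ and in $\leq_2$. Call the ordering \emph{narrow} if there are always at most $k+1$ slots in each order. This is a first-order property of the three orders, and it holds for any ordering witnessing $k$-tameness.

Encode a narrow ordering by a word of length $n$. For each of $\leq_1$ and $\leq_2$, the $i$-th letter records which slot contains $p_i$, whether $p_i$ is the first point of that slot, and whether it is the last. In each order the number of slots starts at $1$, and each letter changes it by $-1$, $0$ or $1$. A non-empty word is an encoding if and only if every letter refers to existing slots, neither number ever exceeds $k+1$, and both end at $0$. The encodings therefore form a regular language.

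A word determines the permutation and its ordering. Indeed, for $i<j$ a finite automaton can compare $p_i$ with $p_j$ in either order, by keeping track from time $i$ of the number of slots below $p_i$. By the B\"uchi--Elgot--Trakhtenbrot theorem, which identifies regular and MSO-definable sets of words, $\leq_1$ and $\leq_2$ are MSO-definable relations on the positions of the word.

For $\sigma\in\cP$, take the least $i\leq k$ such that $\varphi_i$ defines a narrow ordering for some choice of its unary predicates. View the possible choices as colourings of the points, read from left to right, and take the lexicographically least. Call the resulting ordering \emph{canonical}. It is defined in $\sigma$ by an MSO formula without parameters.

For any MSO sentence $\Psi$, the words encoding a member of $\cP^\Psi$ with its canonical ordering now form an MSO-definable, hence regular, language. This language has exactly one word for each member of $\cP^\Psi$. Conversely, the canonical ordering and the letter attached to each point are MSO-definable in $\sigma$. So every regular sublanguage corresponds to an MSO sentence.
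\end{proof}

\subsection{Monotone intervals}

Rationality alone does not give a limit law, since the coefficients of a rational function may behave periodically. We exclude this by varying the lengths of \emph{monotone intervals}, that is, monotone sets of points which are consecutive in both orders. We first show that these are plentiful in every proper class. The counting follows Kesten's pattern theorem~\cite{K}; see~\cite{AM} for earlier uses of Kesten's ideas for permutations.

\begin{lemma}\label{lem:pattern}
Let $\cP$ be a proper class with upper growth rate $\beta\geq1$, and let $L\geq2$. There is an $\eta>0$ such that at most $\beta^n2^{-\eta n+o(n)}$ members of $\cP_n$ have at most $\eta n$ points lying in monotone intervals of length $L$.
\end{lemma}
\begin{proof}
By the Marcus--Tardos theorem~\cite{MT}, there is an integer $c$ such that any division of a member of $\cP$ into $m$ columns and $m$ rows has at most $cm$ non-empty cells. Put $t=8cL^2$ and $T=32ct^2$. Let $\sigma\in\cP_n$ with $n$ large. Divide both axes into intervals of length $t$ to form \emph{small} rows, columns and cells, and into intervals of length $T$ to form \emph{large} ones. The last intervals may be shorter.

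Call a point \emph{poor} if its large cell has at most $2t$ points. At most $4t^2c\lceil n/T\rceil\leq n/4$ points share a small row or column with a poor point. At most $L^2c\lceil n/t\rceil\leq n/4$ points lie in small cells with fewer than $L^2$ points. So at least $n/(2t)$ small cells have $L^2$ or more points and no poor point in their row or column. In each of them choose a monotone subsequence of length $L$, and call its first point a \emph{root}. Since $G(\sigma)$ has maximum degree at most $4$, we can select at least $\gamma n$ roots at pairwise distance greater than $10T$, where $\gamma>0$ is a constant.

To \emph{clear} a root, delete all points in its small row and column except the chosen subsequence. This deletes fewer than $2t$ points and turns the subsequence into a monotone interval. Suppose $\sigma$ has at most $\eta n$ points in monotone intervals of length $L$. Clear any $m=\lfloor\eta n\rfloor$ of the selected roots, obtaining $\sigma'\in\cP$. We claim that $\sigma$ and the set of cleared roots can be recovered from $\sigma'$ in at most $C^m$ ways, where $C\geq1$ does not depend on $\eta$.

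A monotone interval of length $L$ in $\sigma'$ is either one in $\sigma$, or contains one of the at most $4tm$ pairs that have become consecutive in one of the orders. Such intervals cover at most $\eta n+8tLm$ points, including all the cleared roots. So there are at most $2^{(8tL+2)m}$ possibilities for the set of these roots in $\sigma'$.

Now let $p$ be a point deleted when clearing a root $r$. Since $p$ is not poor and the selected roots are far apart, its large cell contains a surviving point $p'$. The point $p'$ shares a large row or column with $r$, so it is within distance $T$ of $r$ in $G(\sigma')$. In each order, the place where $p$ must be reinserted is next to a point within distance $T$ of $p'$. Thus, given $r$, there are boundedly many possibilities for these places and for the relative orders of the points deleted at $r$. Points deleted at different roots are never reinserted in the same place. This proves the claim.

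If $b_n$ is the number of permutations to be counted, we obtain
\[b_n(\gamma/\eta)^m\leq b_n\binom{\lceil\gamma n\rceil}{m}\leq C^m\sum_{i\leq n}|\cP_i|\leq C^m\beta^n2^{o(n)}.\]
The lemma follows on taking $\eta=\gamma/(2C)$.
\end{proof}

\begin{proposition}\label{prop:aperiodic}
Let $\cP$ be a proper, finitely based class with upper growth rate $\beta>1$, and let $\Psi$ be a first-order sentence. The generating function $F_\Psi(z)$ of $\cP^\Psi$ extends analytically to every point $z_0\neq1/\beta$ with $|z_0|=1/\beta$.
\end{proposition}
\begin{proof}
The set $\cP^\Psi$ is defined among all permutations by one first-order sentence, of quantifier depth $d$ say. Put $L=2^d+1$, and call a maximal monotone interval of length at least $L$ a \emph{run}. Distinct runs are disjoint. Changing the length of a run to any other value at least $L$ leaves the other runs unchanged and creates no new ones. It also preserves membership of $\cP^\Psi$. Indeed, Duplicator wins the $d$-round Ehrenfeucht--Fra\"iss\'e game by copying moves outside the run and using the usual strategy for long linear orders inside it.

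Call $\tau$ \emph{reduced} if all its runs have length exactly $L$, and let $\ell(\tau)$ be their number. For $|z|<1/\beta$ we then have
\begin{equation}\label{eq:runs}
F_\Psi(z)=\sum_{\tau\in\cP^\Psi\text{ reduced}}z^{|\tau|}(1-z)^{-\ell(\tau)}.
\end{equation}
We show that this series converges uniformly near $z_0$, using the fact that $|1-z|>1-1/\beta$ there. Take $\eta$ from Lemma~\ref{lem:pattern}, and choose $0<\delta\leq\eta/L$ with $(1-1/\beta)^{-\delta}<2^\eta$.

By the lemma, the terms with $|\tau|=n$ and $\ell(\tau)\leq\delta n$ have total absolute value at most
\[(\beta|z|)^n\,2^{-\eta n+o(n)}(1-1/\beta)^{-\delta n}.\]
This decays exponentially, uniformly for $z$ near $z_0$.

For the remaining terms, consider the inequalities
\[\frac{1-x}{|1-z|}<1,\qquad\frac{|z|}{x}\left(\frac{1-x}{|1-z|}\right)^{\delta}<1.\]
They hold at $(x,z)=(1/\beta,z_0)$, and hence for some fixed $x\in(0,1/\beta)$ and all $z$ near $z_0$. Each term with $\ell(\tau)>\delta|\tau|$ is then bounded in absolute value by the corresponding term of~\eqref{eq:runs} at $x$, where the series converges.
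\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:width} the class has bounded pathwidth, and this is all we use about its growth. Part (i) is Proposition~\ref{prop:regular}. Let $\beta$ be the upper growth rate. If $\beta=1$, then $\cP$ has polynomial growth and (ii) holds by~\cite{KK}. In this case the limits exist, are rational and are approached with error $O(n^{-1})$, by~\cite[Theorem~1.2]{FMRS}.

Suppose $\beta>1$. By Propositions~\ref{prop:regular} and~\ref{prop:aperiodic}, $F_\Psi$ is rational and its only possible pole in $|z|\leq1/\beta$ is $1/\beta$. Hence
\[|\cP_n^\Psi|=Q_\Psi(n)\beta^n+O(\beta_0^n)\]
for some $\beta_0<\beta$ and some polynomial $Q_\Psi$ with coefficients in $\mathbb Q(\beta)$. For the true sentence $\top$ we have $Q_\top\neq0$, by the definition of $\beta$. This gives (ii). Since $\cP^\Psi\subseteq\cP$, the degree of $Q_\Psi$ is at most that of $Q_\top$, and (iii) follows.
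\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simples}]
A class $\cP$ with finitely many simple permutations is proper, and it is finitely based by Albert and Atkinson~\cite{AA}. As above, we may assume that its upper growth rate $\beta$ exceeds $1$.

A finite set of properties is \emph{query-complete} if the properties in the set satisfied by an inflation $\tau[\theta_1,\dots,\theta_m]$ of a simple permutation $\tau$ are determined by $\tau$ and by those satisfied by the $\theta_i$. Brignall, Huczynska and Vatter~\cite{BHV} proved that the members of $\cP$ having a property from such a set have an algebraic generating function. Up to equivalence there are finitely many sentences of a given quantifier depth. They are query-complete, as one sees by playing the Ehrenfeucht--Fra\"iss\'e game separately in each block. So every $F_\Psi$ is algebraic.

By Proposition~\ref{prop:aperiodic}, the only possible singularity of $F_\Psi$ in $|z|\leq1/\beta$ is $1/\beta$. Singularity analysis~\cite[Theorem~VII.8]{FS} shows that $|\cP_n^\Psi|$ is either exponentially smaller than $\beta^n$, or asymptotic to $\alpha n^c\beta^n$ for some $\alpha>0$ and $c\in\mathbb Q$. The second alternative holds for $|\cP_n|$. The ratio $|\cP_n^\Psi|/|\cP_n|$ is at most $1$, and therefore converges.
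\end{proof}

\subsection{An infinitely based class}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
We use the standard antichain of split-end paths (see for example~\cite{V}). A \emph{fork} is a tree obtained from a path by duplicating one leaf, and a \emph{double fork} is obtained by duplicating both. Let $\mathcal B$ be the class of permutations whose inversion graph has only paths and forks as components. Its sum indecomposable members are the increasing oscillations, possibly with one end inflated by $12$. Their numbers $i_n$ satisfy $i_1=i_2=1$ and $2\leq i_n\leq6$ for $n\geq3$.

The solution of $\sum_ni_n\beta^{-n}=1$ thus satisfies $2<\beta<3$. By the renewal theorem there is a $c>0$ with $c\beta^n\leq|\mathcal B_n|\leq\beta^n$ for all $n$.

For $j\geq5$, let $\mu_j$ be a permutation of length $j+1$ whose inversion graph is a double fork. It is not in $\mathcal B$, but all its proper patterns are. Let $\mathcal A^j$ be the class of all direct sums of copies of $\mu_j$ and indecomposable members of $\mathcal B$ of length at most $j$. Put $e_{j,n}=\beta^{-n}|\mathcal A^j_n\setminus\mathcal B|$. Since $\beta^{-j-1}+\sum_{n\leq j}i_n\beta^{-n}<1$, we have $|\mathcal A^j_n|\leq\beta^n$, and $\mathcal A^j$ has growth rate less than $\beta$. Hence
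\begin{equation}\label{eq:ejn}
e_{j,n}\leq n\beta^{-j-1},\qquad\text{and}\qquad e_{j,n}\to0\text{ as }n\to\infty\text{ for fixed }j.
\end{equation}

At most $6m\beta^{m-j}$ members of $\mathcal B_m$ have a sum component longer than $j$. Put $n_j=\lfloor c\beta^j/12\rfloor$. For $m\leq n_j$, at least $c\beta^m/2$ members of $\mathcal B_m$ have no such component. Counting the permutations with exactly one component $\mu_j$ gives
\[e_{j,n_j}\geq(n_j-j)(c/2)^2\beta^{-j-1},\]
which is bounded away from $0$ for large $j$.

By~\eqref{eq:ejn}, a sufficiently sparse infinite set $J$ satisfies $\liminf_n\sum_{j\in J}e_{j,n}=0$. The class $\cP=\mathcal B\cup\bigcup_{j\in J}\mathcal A^j$ has growth rate $\beta$, again by~\eqref{eq:ejn}. In this class $\mathbb P(\boldsymbol\sigma_n\notin\mathcal B)$ has limit inferior $0$ and positive limit superior.

Finally, a member of $\cP$ lies outside $\mathcal B$ exactly when some sum component has two points of degree $3$ in the inversion graph. This is a first-order property. Indeed, points $p<_1q$ lie in different components exactly when there is a point $r$, with $p\leq_1r<_1q$, such that the points weakly to the left of $r$ lie below all the others.
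\end{proof}

\section*{Appendix}

\subsection*{A formula for the concatenated order: proof of Claim~\ref{claim:formula}}

\begin{proof}
We keep the notation from the proof of Proposition~\ref{prop:good}. Fix an edge of $\Gamma$. For each $j$ with $a\leq j\leq b$, choose internally a \emph{marker} $m_j$ in the box for this edge in the $j$-th copy. Then $m_j\in A_j$, and the markers are monotone in $\leq_1$.

Put $q=4s+1$. For each residue $c$ modulo $q$, let $B_c$ be the union of the $A_j$ with $j\equiv c$. By~\eqref{eq:Aj}, these $A_j$ have their coordinates in pairwise disjoint ranges of slices. Use unary predicates to record, for each point of $A$, which box $I_u\times I_v$ contains it and which sets $B_c$ contain it. For each $c$, and each point of $A_j$ with $j\equiv c$, record also:
\begin{enumerate}[(a)]
\item the parity of $\lfloor j/q\rfloor$;
\item whether the point is $m_j$;
\item the index $i\leq k$ of the formula ordering $A_j$, and the values at this point of the predicates used by that formula.
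\end{enumerate}
This requires finitely many internal predicates.

Fix $c$ and $u\in\Gamma$, and list the points of $B_c$ with a coordinate in $I_u$ in their order along $I_u$. They are grouped by the index $j$, and no group is empty because $A_j\supseteq P_1(S_j)$. The groups are therefore the maximal stretches on which the parity in (a) is constant. So the relation of lying in the same group along $I_u$ is first-order definable.

Each $A_j$ contains a point in the box of every edge of $\Gamma$, since it contains the points in the boxes of the $j$-th copy. Moreover, $\Gamma$ is connected and has at most $s$ vertices. Hence two points of $B_c$ belong to the same $A_j$ with $j\equiv c$ if and only if they are joined by a chain of at most $s$ steps, each within a group along some $I_u$. Thus one formula defines $A_j$ from the parameter $m_j$, uniformly in $j$.

Indices can be compared by comparing their markers in $\leq_1$. For each point $p\in A$ we can therefore define the marker of the least $j$ with $p\in A_j$. Two points with different markers are compared through their markers. Two points with the same marker $m_j$ are compared by the formula recorded in (c), relativised to $A_j$. This defines the required order.
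\end{proof}

\end{document}
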